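# A short proof of global well-posedness for the cubic Schrödinger equation on three-dimensional domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Planchon proved that the cubic Schrödinger equation on a smooth bounded domain of $\mathbb R^3$ is globally well posed, with analytic flow, in $H^s_0$ for $1<s\le3$. We give an elementary proof of this theorem and of the bilinear estimates behind it. One Morawetz identity gives an $L^2$ stability estimate, and comparing a solution with its time translates turns that estimate into Sobolev bounds. The argument also gives global well-posedness in the energy space.

## 1. Results

Let $\Omega\subset\mathbb R^3$ be a domain with smooth boundary and outer normal $n$. Let $A=-\Delta$ with Dirichlet conditions, and let $L=i\partial_t+\Delta$. We write $\|\cdot\|$ for the spatial $L^2$ norm. A function has *frequency $\le\lambda$* if its spectral support for $\sqrt A$ lies in $[0,\lambda]$.

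For bounded $\Omega$, put $H^s=D(A^{s/2})$, with norm $\|A^{s/2}f\|$. This is the space called $H^s_0(\Omega)$ in [P]. We study

$$Lu=\varepsilon|u|^2u,\qquad u|_{\partial\Omega}=0,\qquad u(0)=\phi,\qquad \varepsilon=\pm1. \tag{NLS}$$

Let $G$ be the constant in the Gagliardo–Nirenberg inequality $\|f\|_{L^4}^4\le G\|f\|\|\nabla f\|^3$. Call $\phi$ *admissible* if $\varepsilon=1$, or if $\varepsilon=-1$ and $G\|\phi\|\|\nabla\phi\|<1/4$.

**Theorem A.** *Let $\Omega$ be bounded and $1<s\le3$. For every admissible $\phi\in H^s$, (NLS) has a solution $u\in C(\mathbb R;H^s)$, unique in $L^\infty_{\rm loc}(\mathbb R;H^s)$. For every $T$, the map $\phi\mapsto u\in C([-T,T];H^s)$ is real analytic. If $s\le2$, then $\|u(t)\|_{H^s}\le\exp(Ce^{C|t|})$, with $C=C(\Omega,s,\phi)$.*

For a free solution $f(t)=e^{it\Delta}f(0)$, put

$$B(f)=\|f(0)\|\,\|\nabla f(0)\|+\int_0^T\!\!\int_{\partial\Omega}|\partial_nf|^2 .$$

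**Theorem B.** *Let $\Omega$ be any smooth domain. Let $u,v$ be free solutions of bounded frequency, with $v$ of frequency $\le\lambda$. Then*

$$\int_0^T\|v\nabla u\|^2dt\lesssim\lambda^2\big(\|v(0)\|^2B(u)+\|u(0)\|^2B(v)\big).$$

**Corollary C.** *Suppose also that $u$ has frequency in $[\kappa\mu,\mu]$, with $\kappa>0$ fixed and $\lambda\le\mu$. Let $\theta=1$ if $\Omega$ is bounded, and $\theta=0$ if $\Omega$ is the exterior of a compact non-trapping obstacle. Then*

$$\int_0^T\big(\|uv\|^2+\mu^{-2}\|v\nabla u\|^2\big)dt\lesssim\lambda^2(\mu^{-1}+\theta T)\|u(0)\|^2\|v(0)\|^2 .$$

**Theorem D.** *Let $\Omega$ be bounded. For every admissible $\phi\in H^1$, (NLS) has a solution $u\in C(\mathbb R;H^1)$, unique in $L^\infty_{\rm loc}(\mathbb R;H^1)$. It conserves mass and energy, and depends continuously on $\phi$ in $C([-T,T];H^1)$ for every $T$.*

### Previous work

On compact three-manifolds without boundary, global well-posedness for $s\ge1$ is due to Burq, Gérard and Tzvetkov [BGT1]. Anton [An] treated radial data on the ball. For general bounded domains, the best result I know, and the only proof of it I know, is Planchon's [P]. Theorems A and B contain his Theorems 3.1 and 2.1, and Corollary C recovers his bilinear estimates on bounded and non-trapping domains.

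His proof uses:

- the bilinear virial identity and the $L^4$ estimate of Planchon and Vega [PV];
- the spectral multiplier theory of [IP];
- the endpoint Strichartz estimate of Blair, Smith and Sogge [BSS], which rests on a microlocal parametrix;
- the spaces $U^p$ and $V^p$, with transference and logarithmic interpolation [HHK];
- a case analysis of quadrilinear frequency interactions.

### What is new

The proof of Theorems A and B in Sections 2–4 assumes none of these results. The virial identity is replaced by the ordinary Morawetz identity, proved below, and the other items are not needed. The background consists of textbook facts: the spectral theorem, Sobolev inequalities, elliptic regularity, interpolation, the maximum principle, finite speed of propagation and basic complex analysis.

Three observations account for the simplification.

1. A radial Morawetz weight produces a positive zeroth-order term. This replaces the $L^4$ estimate.
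2. The identity tolerates a forcing term one derivative rougher than the solution. It therefore applies directly to nonlinear solutions and their differences, with no auxiliary function spaces.
3. The equation is autonomous, so $L^2$ stability propagates $H^s$ regularity for $s\le2$. No fractional product estimate is needed in that range.

The conclusions are also stronger. Uniqueness is unconditional, and the growth for $s\le2$ is doubly rather than triply exponential. Theorem B needs no boundary norms of $\Delta v$ or $\Delta^2v$. I have not found Theorem D in the literature.

Several ideas are borrowed. Interaction Morawetz estimates come from [CKSTT], and their tensor product form appears in [CGT]. Their use on domains is from [PV], and Ifrim and Tataru [IT] use them to obtain bilinear bounds directly for nonlinear solutions. Averaging at the wavelength of the low-frequency factor is from [P], which credits Dodson. The logarithmic arguments follow [BG], [Y] and [BGT1]. Trading time regularity for space regularity goes back to Kato [K] and Pecher [Pe].

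## 2. The Morawetz estimate

In this section $\Omega$ is any smooth domain and the constants are absolute. Functions are extended by zero in convolutions. With $\langle z\rangle=(1+|z|^2)^{1/2}$ and $\lambda>0$, put

$$\rho(z)=\lambda^{-1}\langle\lambda z\rangle,\qquad K(z)=\lambda^3\langle\lambda z\rangle^{-7}.$$

Direct computation gives

$$|\nabla\rho|\le1,\quad |\Delta\rho|\le3\lambda,\quad \nabla^2\rho\ge\lambda^{-2}K\,\mathrm{Id},\quad -\Delta^2\rho=15K,\quad |\Delta K|\lesssim\lambda^2K. \tag{1}$$

If $f\in D(A)$, and $\chi$ is real, smooth and bounded with its derivatives, integration by parts gives

$$\operatorname{Re}\int\chi\bar fAf=\int\chi|\nabla f|^2-\frac12\int(\Delta\chi)|f|^2 . \tag{2}$$

For $v$ of frequency $\le\lambda$, define

$$m=K*|v|^2,\qquad Q(u,v)=\int_\Omega m\,\big(|\nabla u|^2+\lambda^2|u|^2\big).$$

**Lemma 1.** *Pointwise,*

$$|v|^2+\lambda^{-2}K*|\nabla v|^2+\lambda^{-4}K*|Av|^2\lesssim m\le\lambda^3\|v\|^2.$$

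*Proof.* The last inequality is clear. For the first, rescale to $\lambda=1$. Choose a Schwartz function $\eta$ with $\int\eta(\tau)\cos(\tau\xi)\,d\tau=\xi^2$ on $[0,1]$. Then $Av=\int\eta(\tau)\cos(\tau\sqrt A)v\,d\tau$.

By finite speed of propagation, the $L^2$ norm of $\cos(\tau\sqrt A)v$ on a ball of radius $r$ is at most that of $v$ on the concentric ball of radius $r+|\tau|$. Since $K$ is a positive superposition of indicators of balls,

$$K*|\cos(\tau\sqrt A)v|^2\le\big\langle(|\cdot|-|\tau|)_+\big\rangle^{-7}*|v|^2\lesssim\langle\tau\rangle^7m .$$

Minkowski's inequality gives $K*|Av|^2\lesssim m$. Now (2), with $\chi=K(x-\cdot)$, gives $K*|\nabla v|^2\lesssim m$.

Finally, the maximum principle gives $|v|\le Y*|(1+A)v|$, where $Y(z)=e^{-|z|}/(4\pi|z|)$. As $\int Y^2/K<\infty$, Cauchy–Schwarz gives $|v|^2\lesssim m$. ∎

**Lemma 2.** *For $w\in L^2$ and $w_\tau=e^{-\tau(A+\lambda^2)}w$,*

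$$\|vw\|^2\lesssim\int_0^\infty Q(w_\tau,v)\,d\tau .$$

*Proof.* By (2) and the bound $|\Delta m|\lesssim\lambda^2m$,

$$-\frac d{d\tau}\int m|w_\tau|^2=2Q(w_\tau,v)-\int(\Delta m)|w_\tau|^2\lesssim Q(w_\tau,v).$$

Integrate in $\tau$ and use $|v|^2\lesssim m$. ∎

Call a function *regular* if it lies in $C^1([0,T];D(A^j))$ for every $j$. Such a function is smooth in $x$ up to the boundary.

Let either $D=\Omega$ and $\Psi=u$, or $D=\Omega\times\Omega$ and $\Psi=u(t,x)v(t,y)$, with $u,v$ regular. The operators $\nabla,\Delta,L$ act on $\Psi$ in all its variables. For a real smooth vector field $q$, bounded with its derivatives, put

$$Z=q\cdot\nabla+\tfrac12\operatorname{div}q,\qquad P=\operatorname{Im}\int_D\bar\Psi\,q\cdot\nabla\Psi,$$

$$V_q=\int_D\Big(2\operatorname{Re}\sum_{j,k}\partial_jq_k\,\partial_j\Psi\,\partial_k\bar\Psi-\tfrac12(\Delta\operatorname{div}q)|\Psi|^2\Big).$$

**Lemma 3 (Morawetz identity).** *If $\partial_n\Psi\in L^2([0,T]\times\partial D)$, which is automatic when $\partial\Omega$ is compact, then*

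$$\int_0^TV_q\,dt=\big[P\big]_0^T+\int_0^T\!\!\int_{\partial D}(q\cdot n)|\partial_n\Psi|^2-2\operatorname{Re}\int_0^T\langle L\Psi,Z\Psi\rangle\,dt . \tag{3}$$

*Proof.* By a cutoff and dominated convergence, we may assume that $q$ has compact support. The operator $Z$ is antisymmetric on functions vanishing on $\partial D$. Since $P=\operatorname{Im}\langle Z\Psi,\Psi\rangle$,

$$P'=-2\operatorname{Im}\langle\partial_t\Psi,Z\Psi\rangle=2\operatorname{Re}\langle L\Psi-\Delta\Psi,Z\Psi\rangle.$$

On $\partial D$ we have $\nabla\Psi=n\,\partial_n\Psi$, so the divergence theorem gives

$$-2\operatorname{Re}\langle\Delta\Psi,q\cdot\nabla\Psi\rangle=\int_D\Big(2\operatorname{Re}\sum_{j,k}\partial_jq_k\,\partial_j\Psi\,\partial_k\bar\Psi-(\operatorname{div}q)|\nabla\Psi|^2\Big)-\int_{\partial D}(q\cdot n)|\partial_n\Psi|^2 .$$

Add identity (2) on $D$, with $\chi=\operatorname{div}q$, and integrate in time. ∎

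Take $\Psi=u(x)v(y)$, with $v$ of frequency $\le\lambda$, and

$$q_0(x,y)=\big(\nabla\rho(x-y),-\nabla\rho(x-y)\big).$$

Then $\Delta\operatorname{div}q_0=-60K(x-y)$, and (1) gives

$$\lambda^2V_{q_0}\ge\iint K(x-y)\Big(2\,|v(y)\nabla u(x)-u(x)\nabla v(y)|^2+30\lambda^2|\Psi|^2\Big).$$

By Lemma 1, the second term controls the contribution of $u(x)\nabla v(y)$:

$$\iint K(x-y)|u(x)\nabla v(y)|^2\lesssim\lambda^2\int m|u|^2=\lambda^2\iint K(x-y)|\Psi|^2.$$

The triangle inequality therefore yields

$$Q(u,v)\lesssim\lambda^2V_{q_0}. \tag{4}$$

**Proof of Theorem B.** We may assume that $B(u)$ and $B(v)$ are finite. Apply (3) with $q=q_0$. Here $L\Psi=0$, $|q_0\cdot n|\le1$, and

$$|P|\le\|v\|^2\|u\|\|\nabla u\|+\|u\|^2\|v\|\|\nabla v\|.$$

These norms are conserved, so (4) gives

$$\int_0^TQ(u,v)\,dt\lesssim\lambda^2\big(\|v(0)\|^2B(u)+\|u(0)\|^2B(v)\big). \tag{5}$$

Finally, $\|v\nabla u\|^2\lesssim Q(u,v)$ by Lemma 1. ∎

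## 3. Stability in $L^2$

In Sections 3–5, $\Omega$ is bounded and constants may depend on it. Fix $\nu\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ with $\nu=n$ on $\partial\Omega$.

**Proposition 4.** *Let $v$ be regular and of frequency $\le\lambda$, where $\lambda\ge1$. Put $\alpha(t)=\lambda\|v(t)\|$. Let $w\in C([0,T];L^2)\cap C^1([0,T];H^{-2})$. Then*

$$\int_0^T\|vw\|^2dt\lesssim\Big(\lambda^{-1}\sup_t\alpha^2+\int_0^T\alpha\,(\alpha+\|Lv\|)\,dt\Big)\sup_t\big(\|w\|^2+\|Lw\|_{H^{-1}}^2\big).$$

*Proof.* Let $u$ be regular, and put $\Psi=u(x)v(y)$ and $N(u)=\|\nabla u\|+\lambda\|u\|+\|Lu\|$. Since $L\Psi=(Lu)(x)v(y)+u(x)(Lv)(y)$,

$$\|\nabla\Psi\|+\lambda\|\Psi\|\lesssim\lambda^{-1}\alpha N(u),\qquad \|L\Psi\|\le\lambda^{-1}(\alpha+\|Lv\|)N(u).$$

Apply (3) with $q=q_0-(\nu(x),\nu(y))$. Then $q\cdot n\le0$, so the boundary term can be dropped. Moreover,

$$|P|\lesssim\|\Psi\|\|\nabla\Psi\|,\qquad |V_q-V_{q_0}|\lesssim\|\nabla\Psi\|^2+\|\Psi\|^2,\qquad \|Z\Psi\|\lesssim\|\nabla\Psi\|+\lambda\|\Psi\|.$$

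Hence (4) gives

$$\int_0^TQ(u,v)\,dt\lesssim\lambda^{-1}\sum_{t\in\{0,T\}}\alpha^2N(u)^2+\int_0^T\alpha\,(\alpha+\|Lv\|)\,N(u)^2\,dt .$$

Take $u=w_\tau$, which is regular for $\tau>0$, and integrate in $\tau$. On the left use Lemma 2. On the right use the spectral theorem, which gives, at each time,

$$\int_0^\infty N(w_\tau)^2d\tau\le\tfrac32\big(\|w\|^2+\|Lw\|^2_{H^{-1}}\big).\qquad∎$$

To obtain analyticity later, we allow systems $Lu=F(u)$. Here $u$ takes values in $\mathbb C^d$, and $F$ is a fixed homogeneous cubic polynomial in $(u,\bar u)$.

A *solution* means a distributional solution in $L^\infty([0,T];H^1)$. If its $H^1$ norm is at most $R$, then $\|Lu\|\lesssim R^3$ by Sobolev's inequality. It is thus Lipschitz into $H^{-1}$, continuous into $L^2\cap L^4$, and $C^1$ into $H^{-2}$. In particular it satisfies Duhamel's formula.

**Proposition 5.** *Let $1<s<2$ and $R>0$. There is $c=c(R,s)>0$ with the following property. Let $u,\tilde u$ be solutions on $[0,T]$, bounded by $R$ in $H^1$ and by $M\ge2$ in $H^s$. If $T\le c/\log M$, then*

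$$\sup_{[0,T]}\|u-\tilde u\|\le2\|u(0)-\tilde u(0)\| .$$

*Proof.* Constants may depend on $R$ and $s$. Put $w=u-\tilde u$ and $W=\sup_t\|w\|$. We have $|Lw|\lesssim(|u|^2+|\tilde u|^2)|w|$, and so

$$\|Lw\|_{H^{-1}}\lesssim\|Lw\|_{L^{6/5}}\lesssim W.$$

Also $\frac d{dt}\|w\|^2=2\operatorname{Im}\langle Lw,w\rangle$, whence

$$W^2\le\|w(0)\|^2+C\int_0^T\!\!\int_\Omega(|u|^2+|\tilde u|^2)|w|^2 . \tag{6}$$

Write $u=\sum_{k\ge0}u_k$, using the spectral projections of $\sqrt A$ onto $[0,1]$ for $k=0$ and onto $(2^{k-1},2^k]$ for $k\ge1$. Put

$$\alpha_k=2^k\|u_k\|,\qquad b_k^2=\int_0^T\alpha_k(\alpha_k+\|Lu_k\|)\,dt,\qquad I_k^2=\int_0^T\!\!\int_\Omega|u_k|^2|w|^2 .$$

By orthogonality, $\sum_k(\alpha_k^2+\|Lu_k\|^2)\lesssim1$ at each time. Thus $\sum_kb_k^2\lesssim T$.

Proposition 4, applied to each pair of components, gives $I_k\lesssim(2^{-k/2}+b_k)W$. Lemma 1 gives $\|u_k\|_{L^\infty}\lesssim2^{k/2}$, so also $I_k\lesssim2^{k/2}T^{1/2}W$. Since

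$$\sum_k\min(2^{-k/2},2^{k/2}T^{1/2})\lesssim T^{1/4},$$

we obtain, for $1\le J\le\infty$,

$$\sum_{k<J}I_k\lesssim\Big(T^{1/4}+\sum_{k<J}b_k\Big)W. \tag{7}$$

So far only the $H^1$ bound has been used.

The $H^s$ bound gives $\alpha_k\lesssim M2^{-(s-1)k}$, and hence $b_k^2\lesssim TM2^{-(s-1)k}$. Split the sum of the $b_k$ at $k_0=\lceil(s-1)^{-1}\log_2M\rceil$, using Cauchy–Schwarz below $k_0$:

$$\sum_kb_k\lesssim\sqrt{k_0T}+\sqrt T\lesssim\sqrt{T\log M}.$$

The same bounds hold for $\tilde u$. By (6), and (7) with $J=\infty$,

$$W^2\le\|w(0)\|^2+C\big(\sqrt T+T\log M\big)W^2 .$$

For small $c$ the last term is at most $W^2/2$. ∎

## 4. Proof of Theorem A

### Stability implies regularity

Put $\omega(f,h)=\|(e^{ih\Delta}-1)f\|$. The spectral theorem gives

$$\int_0^\infty\omega(f,h)^2\frac{dh}{h^{1+s}}=c_s\|f\|_{H^s}^2\quad(0<s<2),\qquad \sup_{h>0}\frac{\omega(f,h)}h=\|f\|_{H^2}. \tag{8}$$

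**Lemma 6.** *Let $u$ and $T$ be as in Proposition 5, and let $\phi=u(0)$. Then $u\in C([0,T];H^s)$ and, with $C=C(R,s)$,*

$$\|u(t)\|_{H^s}\le2\|\phi\|_{H^s}+CT^{1-s/2},\qquad \|u(t)\|_{H^2}\le2\|\phi\|_{H^2}+C. \tag{9}$$

*Proof.* Duhamel's formula gives $\|u(t')-e^{i(t'-t)\Delta}u(t)\|\le C|t'-t|$. If $0<h\le t$, apply Proposition 5 to $u$ and $u(\cdot+h)$ on $[0,t-h]$:

$$\omega(u(t),h)\le\|u(t)-u(t-h)\|+Ch\le2\|u(h)-\phi\|+Ch\le2\omega(\phi,h)+3Ch .$$

If $h>t$, comparing $u(t)$ with $e^{it\Delta}\phi$ gives $\omega(u(t),h)\le\omega(\phi,h)+2Ct$. Thus for all $h>0$,

$$\omega(u(t),h)\le2\omega(\phi,h)+3C\min(h,T).$$

Now (8) gives (9). This majorant is independent of $t$, and $u$ is continuous in $L^2$. Dominated convergence in (8), applied to $u(t)-u(t')$, therefore gives continuity in $H^s$. ∎

We now prove the theorem. By the symmetry $u(t)\mapsto\bar u(-t)$, it suffices to consider $t\ge0$.

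### Step 1. The classical local theory for $2\le s\le3$

In this range,

$$\|f_1f_2f_3\|_{H^s}\lesssim\sum_i\|f_i\|_{H^s}\prod_{j\ne i}\|f_j\|_{H^2}. \tag{10}$$

Indeed, the product lies in $H^2$. Its Laplacian is the sum of

$$S_{a,b}f=ab\,\Delta f+2a\,\nabla b\cdot\nabla f$$

over the cyclic permutations $(a,b,f)$ of $(f_1,f_2,f_3)$. The embeddings $W^{1,2}\subset L^6$ and $W^{2,2}\subset L^\infty$ show that $S_{a,b}$ maps $H^2\to L^2$ and $H^3\to H^1$, with norm $\lesssim\|a\|_{H^2}\|b\|_{H^2}$. The factor $a$ supplies the zero trace. By interpolation $S_{a,b}$ maps $H^s\to H^{s-2}$, which proves (10).

Picard iteration in $C([0,T];H^s)$ now gives local solutions that depend analytically on the data. By (10) and Gronwall's lemma, they continue as long as their $H^2$ norm is bounded.

For (NLS), these solutions conserve $\|u\|$ and the energy

$$E=\tfrac12\|\nabla u\|^2+\tfrac\varepsilon4\|u\|_{L^4}^4.$$

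For admissible data it follows that $\|u(t)\|_{H^1}\le R$, where $R$ depends only on an upper bound for $\|\phi\|_{H^1}$. This is clear if $\varepsilon=1$. If $\varepsilon=-1$, it is enough that $G\|\phi\|\|\nabla\phi\|\le1/2$. In that case, as long as $\|\nabla u\|\le2\|\nabla\phi\|$, we have

$$\tfrac14\|\nabla u\|^2\le E\le\tfrac12\|\nabla\phi\|^2 . \tag{11}$$

By continuity, (11) holds throughout the lifespan.

### Step 2. A uniform time step

In Steps 2–5, fix $1<s<2$. Let $u$ be the maximal $H^2$ solution with data $\phi\in H^2$, where $\|\phi\|_{H^s}\le M$ and $M\ge2$. Suppose that $\|u\|_{H^1}\le R$ as long as $\|u\|_{H^s}\le4M$.

Put $T=c/\log M$, with $c=c(R,s)$ small. On any initial subinterval of $[0,T]$, Lemma 6 improves the $H^s$ bound $4M$ to $3M$ and bounds the $H^2$ norm. By continuity and Step 1, $u$ exists on $[0,T]$ and satisfies

$$\|u(t)\|_{H^s}\le3M,\qquad\|u(t)\|_{H^2}\le2\|\phi\|_{H^2}+C . \tag{12}$$

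### Step 3. Approximation

For $\phi\in H^s$, let $u^j$ be the $H^2$ solution with data $\phi^j=\mathbf 1_{[0,j]}(\sqrt A)\phi$. Suppose the $u^j$ exist on some interval $[0,T]$ and are uniformly bounded there in $H^s$.

Proposition 5, applied on finitely many subintervals, shows that they are Cauchy in $C([0,T];L^2)$. By interpolation they converge in $C([0,T];H^1)$. The limit is a solution with data $\phi$ and the same $H^s$ bound. It is continuous in $H^s$ by Lemma 6, and unique in $L^\infty([0,T];H^s)$ by Proposition 5.

### Step 4. Global existence

Consider (NLS) with admissible $\phi\in H^s$. The $\phi^j$ are admissible, so Step 1 gives one bound $R$ for all the $u^j$ throughout their lifespans.

Put $M_\ell=3^\ell(2+\|\phi\|_{H^s})$, and apply Step 2 successively with $M=M_0,M_1,\dots$. After $N$ steps we reach the time

$$t_N=\sum_{\ell<N}\frac c{\log M_0+\ell\log3}\ \ge\ \frac c{\log3}\,\log\frac{\log M_N}{\log M_0}\ \longrightarrow\ \infty .$$

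So every $u^j$ is global. On $[t_N,t_{N+1}]$ it satisfies

$$\|u^j(t)\|_{H^s}\le3M_N\le3M_0^{\exp(Ct)} .$$

Step 3 gives the global solution with data $\phi$, and it obeys the same bound.

If $\phi\in H^2$, the iteration applies to $u$ itself. Then (12) gives $\|u(t)\|_{H^2}\le2^{N+1}(\|\phi\|_{H^2}+C)$ on $[t_N,t_{N+1}]$, which is again a doubly exponential bound. Together with Step 1, this proves the theorem for all exponents in $[2,3]$.

### Step 5. Analyticity for $1<s<2$

Take $d=2$ and

$$F(u_1,u_2)=\varepsilon\,(u_1^2\bar u_2,\ u_2^2\bar u_1).$$

On the diagonal $u_1=u_2$ this system is (NLS). In the unknown $U=(u_1,\bar u_2)$ it is a complex polynomial system, so its $H^2$ flow is holomorphic in $U(0)$.

On the ball $\|U(0)\|_{H^s}<M$, Step 2 applies with $R=CM$. Steps 2 and 3 therefore define a bounded solution map $\Phi$ from this ball to $C([0,T];H^s)$, with $T=T(M)$.

Consider the functionals $U\mapsto\langle U(t),e\rangle_{H^s}$, where $t\in[0,T]$ and $e$ is a unit vector of bounded frequency. On every complex line, the composition of such a functional with $\Phi$ is a bounded pointwise limit of holomorphic functions, by Step 3. Hence it is holomorphic.

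These functionals determine the norm of $C([0,T];H^s)$. Cauchy's estimates hold uniformly over them, and so hold in norm. Thus $\Phi$ is bounded and holomorphic on complex lines, which implies that it is holomorphic.

Restricting to the diagonal shows that the local flow of (NLS) is real analytic. On any compact time interval, the flow near a given global solution is obtained by composing finitely many such local flows. This completes the proof of Theorem A. ∎

## 5. The energy space: proof of Theorem D

Let $u,\tilde u$ be solutions bounded by $R$ in $H^1$, and use the notation of Proposition 5. In (7) we have $\sum_{k<J}b_k\lesssim\sqrt{JT}$. The remaining frequencies satisfy

$$\Big\|w\sum_{k\ge J}u_k\Big\|\le\|w\|_{L^6}\Big\|\sum_{k\ge J}u_k\Big\|_{L^3}\lesssim2^{-J/2},$$

by interpolation between $L^2$ and $L^6$. So (6) becomes

$$W^2\le\|w(0)\|^2+C(\sqrt T+JT)W^2+CT2^{-J}.$$

Take $J=2\ell$ and $T=c/\ell$, with $c=c(R)$ small. Then $W^2\le2\|w(0)\|^2+4^{-\ell}$. Iterating $\ell$ times gives

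$$\sup_{[0,c]}\|w\|^2\le2^\ell\|w(0)\|^2+2^{-\ell}\qquad\text{for every integer }\ell\ge1. \tag{13}$$

This proves uniqueness. It also shows that, among solutions bounded by $R$ in $H^1$, the map from data in $L^2$ to $C([0,T];L^2)$ is uniformly continuous for every $T$.

For admissible $\phi\in H^1$, the global solutions $u^j$ with data $\phi^j$ are uniformly bounded in $H^1$. By (13) and interpolation they converge in $C([-T,T];L^2\cap L^4)$ for every $T$. The limit $u$ is a solution with constant mass, and $E(u(t))\le E(\phi)$ by weak lower semicontinuity.

Now repeat the construction from the data $u(t)$. In the focusing case this is allowed, because (11) gives $G\|u(t)\|\|\nabla u(t)\|<1/2$. By uniqueness we recover $u$, so $E(\phi)\le E(u(t))$. Thus energy is conserved, and $\|\nabla u(t)\|$ is continuous. Since $u$ is weakly continuous in $H^1$, it is strongly continuous.

Finally, let admissible data $\psi_j$ converge to $\phi$ in $H^1$, let $v^j$ be the corresponding solutions, and let $t_j\to t$. By (13), $v^j(t_j)\to u(t)$ in $L^2\cap L^4$ and weakly in $H^1$. The energies converge, so the convergence is strong in $H^1$. This proves continuous dependence, locally uniformly in time. ∎

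## 6. Proof of Corollary C

It suffices to show that every free solution $f$ of frequency $\le\mu$ satisfies

$$B(f)\lesssim(\mu+\theta T\mu^2)\|f(0)\|^2 . \tag{14}$$

Indeed, the gradient estimate then follows from Theorem B. For $uv$, use Lemma 2, apply (5) to each free solution $u_\tau$, and note that $\int_0^\infty\|u_\tau(0)\|^2d\tau\lesssim\mu^{-2}\|u(0)\|^2$.

Choose $\nu$ as in Section 3, and let $S$ be the intersection of $\Omega$ with a ball containing its support. Identity (3), with $D=\Omega$ and $q=\nu$, gives

$$B(f)\lesssim\mu\|f(0)\|^2+\int_0^T\|f\|^2_{W^{1,2}(S)}\,dt . \tag{15}$$

For bounded $\Omega$, this and Poincaré's inequality prove (14).

In the non-trapping case we use, as [P] does, the local smoothing estimate [BGT2]. It states that, for bounded $S$,

$$\int_{\mathbb R}\|f\|^2_{W^{1,2}(S)}\,dt\lesssim\|(1+A)^{1/4}f(0)\|^2 .$$

This estimate is used nowhere else in the paper. It gives $B(f)\lesssim(1+\mu)\|f(0)\|^2$, which proves (14) for $\mu\ge1$.

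For $\mu<1$, take $\lambda=\mu$ and $m=K*|f|^2$. Apply (3) with $D=\Omega$ and $q=\nabla\rho$. By (1), $V_q\gtrsim m(t,0)$. Also $|q|\le\mu|x|\lesssim\mu$ on $\partial\Omega$. Therefore

$$\int_0^Tm(t,0)\,dt\lesssim\mu\|f(0)\|^2+\mu B(f)\lesssim\mu\|f(0)\|^2 .$$

Lemma 1, applied to $f$ and to $Af$, gives $|f|^2+|Af|^2\lesssim m(t,x)\lesssim m(t,0)$ for $x$ in any fixed bounded set. Identity (2), with $\chi$ a cutoff, then gives $\|f\|_{W^{1,2}(S)}^2\lesssim m(t,0)$. Inserting this in (15) proves (14). ∎
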